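\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cc}{\mathsf{c}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vexp}{\exp^{\varoast}}
\newcommand{\cexp}{\exp^{\boxast}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

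\title[LDPC Codes with Quasi-Polynomial Degrees]{Irregular LDPC Codes Achieve Capacity under\\ Belief Propagation with Quasi-Polynomial Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider standard irregular low-density parity-check ensembles, specified by one pair of degree distributions, under belief propagation decoding. On the binary erasure channel, a gap $\epsilon$ to capacity is attained with degrees polynomial in $1/\epsilon$. The stability condition prevents the classical erasure designs from achieving capacity on other channels.

We prove that on every other binary-input memoryless output-symmetric channel, a gap $\epsilon$ is attained with degrees at most $\exp(\ln^{O(1)}(1/\epsilon))$ and with $\epsilon^{-1}\ln^{O(1)}(1/\epsilon)$ iterations. The ensembles use no spatial coupling, no puncturing, and no variable nodes of degree two. Their degree distributions are approximately log-normal, and decoding proceeds as a wave that moves from high to low variable degrees. We show that the shape of this wave is linearly stable and that its speed depends very regularly on the degree distributions. This lets us satisfy the matching condition up to an error that is exponentially small in a power of the logarithm of the maximum degree.
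\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Low-density parity-check (LDPC) codes~\cite{Gal63} are commonly designed by choosing two degree distributions, connecting the nodes at random, and analyzing belief propagation (BP) by density evolution~\cite{RU01}. For the binary erasure channel (BEC) this method is well understood. The heavy-tail Poisson sequence~\cite{LMSS01} and the right-regular sequence~\cite{Sho99} come within $\epsilon$ of capacity with degrees polynomial in $1/\epsilon$.

For other binary-input memoryless output-symmetric (BMS) channels, numerical optimization comes remarkably close to capacity~\cite{RSU01}. Degrees up to $8000$ give a threshold within $0.0045$~dB of the Shannon limit on the Gaussian channel~\cite{CFRU01}. Two questions have accompanied these experiments: can the gap be made arbitrarily small, and at what cost? The first is recorded as open in~\cite{Gur06}; see also~\cite{Sas09}. On the second, Khandekar and McEliece~\cite{KM01} conjectured a decoding cost of order $\epsilon^{-1}\ln(1/\epsilon)$ per bit, and Sason and Urbanke~\cite{SU03} showed that an average degree of order $\ln(1/\epsilon)$ is necessary under any decoder. We know of no published upper bound on the required degrees for a channel other than the BEC.

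Liu and Urbanke~\cite{LU21} examined the most direct approach, which is to reuse the erasure designs. They proved that the heavy-tail Poisson sequence fails on every channel with a larger Bhattacharyya parameter than the BEC it was designed for, and gave evidence that the right-regular sequence fails too. The cause is that both sequences use so many variable nodes of degree two that the stability condition is asymptotically tight. Capacity is achieved under BP by spatially coupled ensembles~\cite{KRU13,KYMP14,Kas26}, but these carry structure beyond a pair of degree distributions. Here we return to the standard ensembles and bound the cost of approaching capacity with them.

\subsection{Main Results and Outline}

\begin{theorem}\label{thm:main}
Let $\cc$ be a BMS channel of capacity $C$ that is not an erasure channel. For every sufficiently small $\epsilon>0$ there is a degree distribution pair $(\lambda,\rho)$ with the following properties.
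\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item The design rate is at least $C-\epsilon$.
\item The variable degrees lie in $[3,D]$ and the check degrees in $[2,D]$, where $D\leqslant\exp(\ln^{130}(1/\epsilon))$.
\item There is a $J\leqslant\epsilon^{-1}\ln^{130}(1/\epsilon)$ such that, for every $j\geqslant0$, the error probability of density evolution on $\cc$ after $J+j$ iterations is at most $2^{-2^j}$.
\end{enumerate}
\end{theorem}

By the concentration theorem of~\cite{RU01}, almost all long codes in the ensemble follow density evolution for any fixed number of iterations. Together with the erasure designs, Theorem~\ref{thm:main} thus shows that standard ensembles achieve the capacity of every BMS channel at a decoding cost per bit that is quasi-polynomial in $1/\epsilon$. The number of iterations agrees, up to logarithmic factors, with the order $1/\epsilon$ suggested in~\cite{KM01}. The degree bound remains larger than that conjecture requires. The pair $(\lambda,\rho)$ depends on the channel, and we have not optimized the exponent.

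The proof has three parts.

\begin{enumerate}[nosep,leftmargin=*]
\item[--] \textit{The wave}. We give each node a Poisson degree with a random mean. Section~\ref{sec:poisson} describes the resulting density evolution in a Hilbert space. If the logarithms of the means are uniformly distributed, then density evolution is invariant under scaling. Section~\ref{sec:wave} shows that it then has a ray of fixed points when the rate equals capacity, and that this ray attracts nearby states exponentially fast.
\item[--] \textit{Matching}. An actual ensemble needs a distribution that decays at both ends. We use a bell-shaped one of width $\sigma$ on the logarithmic scale, for which the degrees are roughly exponential in $\sigma$. In Section~\ref{sec:match} we correct this distribution so that a whole curve of fixed points survives, up to an error $\exp(-\sigma^{\Omega(1)})$. This is the main step. An error polynomial in $1/\sigma$ would only give degrees exponential in a power of $1/\epsilon$.
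\item[--] \textit{Rate and decoding}. In Section~\ref{sec:proof} we show that such a curve forces the rate to be close to capacity, and that a fraction $\epsilon$ of extra checks drives the decoder along it.
\end{enumerate}

Several ingredients come from earlier work. The matching condition for BMS channels is due to M\'easson \textit{et al}.~\cite{MMRU09}. The picture of a decoding wave comes from spatial coupling~\cite{KRU13}, and our potential function and the moment form of our inner product are adapted from Kumar \textit{et al}.~\cite{KYMP14}. On the BEC, the scale-invariant system is a limit of the self-matched distributions of Pfister and Sason~\cite{PS07}. The iteration on shrinking complex domains in Section~\ref{subsec:correct} follows the averaging method of Neishtadt~\cite{Nei84}.

\subsection{Preliminaries}

Standard facts are taken from~\cite[Chapter~4]{RU08}. The channel $\cc$ is fixed throughout. Implied constants depend only on $\cc$, and $o(1)$ refers to $\epsilon\to0$.

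\subsubsection{BMS Channels}
We write $z$ for half of a log-likelihood ratio and $\tau=\tanh z$. A BMS channel is identified with the distribution of $|\tau|$ on $[0,1]$. With $\Delta_\tau$ the point mass at $\tau$, the useless channel is $\Delta_0$ and the perfect channel is $\Delta_1$. Our assumption is that $\cc((0,1))>0$. The variable and check convolutions are the bilinear operations on finite signed measures given by
\[
\Delta_u\varoast\Delta_\tau=\sum_{\pm}\frac{1\pm u\tau}{2}\,\Delta_{|u\pm\tau|/(1\pm u\tau)},\qquad \Delta_u\boxast\Delta_\tau=\Delta_{u\tau}.
\]
The entropy and Bhattacharyya functionals are $\HH(\hh)=\int h_2(\frac{1-\tau}{2})\dd\hh$ and $\BB(\hh)=\int\sqrt{1-\tau^2}\dd\hh$, where $h_2$ is the binary entropy function. We set
\[
\kappa=\HH(\cc)=1-C\in(0,1).
\]
For probability measures, $\BB$ bounds the error probability, $\BB$ is multiplicative under $\varoast$, and
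\begin{gather}
1-\BB(\xx\boxast\yy)\geqslant(1-\BB(\xx))(1-\BB(\yy)),\label{eq:bhat}\\
\HH(\xx\varoast\yy)+\HH(\xx\boxast\yy)=\HH(\xx)+\HH(\yy).\label{eq:dual}
\end{gather}

\subsubsection{Degradation}
For a nonnegative $2\times2$ matrix $G$ and a function $\phi$ on $[-1,1]$, let $(e_1,e_2)^{\mathsf T}=G\,(\frac{1+\tau}2,\frac{1-\tau}2)^{\mathsf T}$, $\tau'=(e_1-e_2)/(e_1+e_2)$, and $\phi^G(\tau)=(e_1+e_2)\phi(\tau')$. Differentiation gives
\begin{equation}\label{eq:persp}
(\phi^G)''(\tau)=\det(G)^2(e_1+e_2)^{-3}\phi''(\tau').
\end{equation}
For even $\phi$, the integral of $\phi$ against $\Delta_u\varoast\Delta_\tau$ is the average of $\phi^G(\tau)$ over the two matrices $G=\mathrm{diag}(1\pm u,1\mp u)$. Its integral against $\Delta_u\boxast\Delta_\tau$ is $\phi^G(\tau)$ for the stochastic matrix with diagonal entries $(1+u)/2$.

For a signed measure $\hh$ of total mass zero, we write $\hh\succeq0$ if $\int\phi\dd\hh\geqslant0$ for all even continuous convex $\phi$. For two channels, $\xx-\xx'\succeq0$ says that $\xx'$ is degraded with respect to $\xx$. Either convolution with a positive measure preserves this order.

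\subsubsection{Density Evolution}
Let $\lambda(x)=\sum_i\lambda_ix^{i-1}$ and $\rho(x)=\sum_i\rho_ix^{i-1}$ be degree distributions from the edge perspective. The design rate is $1-\int_0^1\rho/\int_0^1\lambda$. Density evolution is the recursion
\[
X_0=\cc,\qquad Y_{j+1}=\sum_i\rho_iX_j^{\boxast(i-1)},\qquad X_{j+1}=\cc\varoast\sum_i\lambda_iY_{j+1}^{\varoast(i-1)}.
\]

\section{Density Evolution with Poisson Degrees}\label{sec:poisson}

\subsection{Two Diagonal Representations}

For a finite signed measure $\hh$, an integer $k\geqslant1$ and a real $\xi$, define
\[
m_k(\hh)=\int\tau^{2k}\dd\hh,\qquad \tilde\hh(\xi)=\int\sech(z)\cos(\xi z)\dd\hh .
\]
Each $m_k$ is multiplicative under $\boxast$. Each $\tilde\hh(\xi)$ is multiplicative under $\varoast$, because $(1\pm\tanh z\tanh z')\sech(z\pm z')=\sech z\sech z'$. Also $\tilde\hh(0)=\BB(\hh)$. We use the weights
\[
\gamma_k=\frac1{2k(2k-1)\ln2},\qquad w(\xi)=\frac{\sech(\pi\xi/2)}{2(1+\xi^2)\ln2}.
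\]

\begin{lemma}\label{lem:hilbert}
Both weights have total mass one, and $\HH(\hh)=\hh([0,1])-\sum_k\gamma_km_k(\hh)=\int_{\mathbb R}w\tilde\hh\dd\xi$. For $\hh,\hh'$ of total mass zero,
\begin{equation}\label{eq:inner}
\langle\hh,\hh'\rangle:=\HH(\hh\varoast\hh')=-\HH(\hh\boxast\hh')=\sum_k\gamma_km_k(\hh)m_k(\hh')=\int_{\mathbb R}w\,\tilde\hh\,\tilde\hh'\dd\xi .
\end{equation}
Let $\cH$ be the completion for this inner product. The two transforms identify $\cH$ with $\ell^2(\gamma)$ and with the even functions in $L^2(w)$, respectively.
\end{lemma}

\begin{proof}
The first formula for $\HH$ is the Taylor series of $h_2$. The function $\chi(z)=\cosh(z)h_2(\frac{1-\tanh z}2)$ decays exponentially and solves $\chi-\chi''=\sech(z)/\ln2$. Fourier inversion gives $\chi(z)=\int w(\xi)\cos(\xi z)\dd\xi$, which is the second formula. Taking $\hh=\Delta_1$ in the first formula and $\hh=\Delta_0$ in the second gives the total masses. Equation~\eqref{eq:inner} follows from~\eqref{eq:dual} by bilinearity. Both transforms have dense range: a sequence orthogonal to all $\Delta_\tau-\Delta_0$ has a vanishing power series, and an even function orthogonal to all $\Delta_\tau-\Delta_1$ has a vanishing cosine transform.
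\end{proof}

\subsection{Profiles}

Let $\cX$ be the set of positive measures on $[0,1)$ with $\BB<\infty$, and $\cY$ the set of positive measures on $(0,1]$ with $m_1<\infty$. Their total masses may be infinite. A measure on $[0,1]$ is regarded as an element of $\cX$ or $\cY$ by deleting its atom at $1$ or at $0$, respectively. We embed these sets in $\cH$ by
\[
[\xx]=\int(\Delta_\tau-\Delta_1)\,\xx(\mathrm d\tau),\qquad[\yy]=\int(\Delta_\tau-\Delta_0)\,\yy(\mathrm d\tau).
\]
By~\eqref{eq:inner}, $\|[\xx]\|\leqslant\BB(\xx)$ and $\|[\yy]\|\leqslant m_1(\yy)$. We omit the brackets inside norms, linear maps and order relations. The coordinates of $[\xx]$ are $-\psi_\xx(k)$ and $\tilde\xx(\xi)$, and those of $[\yy]$ are $m_k(\yy)$ and $-\omega_\yy(\xi)$, where
\[
\psi_\xx(k)=\int(1-\tau^{2k})\dd\xx,\qquad\omega_\yy(\xi)=\int(1-\sech z\cos\xi z)\dd\yy .
\]
Note that $\psi_\xx$ is nondecreasing and that $\omega_\yy(\xi)\geqslant\omega_\yy(0)\geqslant m_1(\yy)/2$.

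Let $\cexp(t\xx)$ be the distribution of the product of the points of a Poisson process of intensity $t\xx$. Let $\vexp(s\yy)$ be the channel obtained by adding independent log-likelihood ratios, one for each point of a Poisson process of intensity $s\yy$. A point $\tau\leqslant1/2$ contributes a term with mean and variance $O(\tau^2)$. Hence the sum converges, and it is finite unless some point equals $1$. For finite measures, these are the exponentials of $t[\xx]$ and $s[\yy]$ in the two convolution algebras.

A \emph{profile} is a nonnegative function $A$ on $(0,\infty)$ whose Laplace transform $\hat A$ is finite on $(0,\infty)$. For profiles $A$ and $B$ define
\[
\VV_A(\yy)=\int_0^\infty A(s)\,\cc\varoast\vexp(s\yy)\dd s,\qquad\CC_B(\xx)=\int_0^\infty B(t)\cexp(t\xx)\dd t,\qquad\TT_{A,B}=\CC_B\circ\VV_A .
\]
In coordinates,
\begin{equation}\label{eq:coord}
\widetilde{\VV_A(\yy)}(\xi)=\tilde\cc(\xi)\hat A(\omega_\yy(\xi)),\qquad m_k(\CC_B(\xx))=\hat B(\psi_\xx(k)).
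\end{equation}
For integrable profiles and finite measures, $\VV_A$ and $\CC_B$ are monotone for $\succeq$, as one sees by differentiating along a segment.

\section{The Decoding Wave}\label{sec:wave}

We first study the constant profiles $A=1$ and $B=\kappa$. By~\eqref{eq:coord}, for $q,r>0$,
\begin{equation}\label{eq:homog}
\TT_{r,\kappa}(q\yy)=(q/r)\,\TT_{1,\kappa}(\yy).
\end{equation}
The three lemmas of this section are proved in Appendix~\ref{app:wave}.

\begin{lemma}\label{lem:wave}
There are $\yy_\star\in\cY$ and $\xx_\star\in\cX$ with $m_1(\yy_\star)=1$, $\xx_\star=\VV_1(\yy_\star)$ and $\yy_\star=\CC_\kappa(\xx_\star)$. The measure $\xx_\star$ has infinite mass.
\end{lemma}

Write $\psi_\star=\psi_{\xx_\star}$ and $\omega_\star=\omega_{\yy_\star}$. Then $\psi_\star(1)=\kappa$ and $\psi_\star(k)\to\infty$. Let $\sV$ be the operator on $\cH$ that multiplies the Fourier coordinate by $\tilde\cc/\omega_\star^2$, and let $\sC$ multiply the $k$-th moment by $\kappa/\psi_\star(k)^2$. Both are bounded and self-adjoint, and $\sC$ is positive and compact. By~\eqref{eq:coord},
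\begin{equation}\label{eq:eigen}
\sV[\yy_\star]=-[\xx_\star],\qquad\sC(-[\xx_\star])=[\yy_\star].
\end{equation}
Put $\cL=\sC\sV$ and $\ell(\hh)=-\langle[\xx_\star],\hh\rangle/\kappa$. Then $\cL\yy_\star=\yy_\star$, $\ell\circ\cL=\ell$ and $\ell(\yy_\star)=1$.

\begin{lemma}\label{lem:gap}
The restriction of $\cL$ to $\ker\ell$ has spectral radius less than $1$.
\end{lemma}

Fix $\vartheta<1$ larger than this spectral radius, and define
\[
N(\hh)=\sup_{j\geqslant0}\vartheta^{-j}\|\cL^j(\hh-\ell(\hh)\yy_\star)\|,\qquad|\hh|=|\ell(\hh)|+N(\hh).
\]
The norm $|\cdot|$ is equivalent to $\|\cdot\|$. The seminorm $N$ satisfies $N(\yy_\star)=0$ and $N(\cL\hh)\leqslant\vartheta N(\hh)$. We fix $\delta=(1-\vartheta)^2/20$, and we measure profiles in the norm $\|A\|_*=\int_0^\infty(1+s)e^{-\kappa s/4}|A(s)|\dd s$.

\begin{lemma}\label{lem:lin}
For $(A,B)$, $\xx$ and $\yy,\yy'$ in fixed small neighborhoods of $(1,\kappa)$, $\xx_\star$ and $\yy_\star$, the maps $(A,\yy)\mapsto\VV_A(\yy)$ and $(B,\xx)\mapsto\CC_B(\xx)$ are Lipschitz, and
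\begin{equation}\label{eq:lin}
|\TT_{A,B}(\yy)-\TT_{A,B}(\yy')-\cL(\yy-\yy')|\leqslant\delta\,|\yy-\yy'|.
\end{equation}
\end{lemma}

\section{Matching a Slowly Varying Profile}\label{sec:match}

The remaining parameters are
\begin{equation}\label{eq:param}
\Lambda=4\ln(1/\epsilon),\qquad M=\lceil C_0\Lambda\rceil,\qquad K=M^{25},\qquad\sigma=K^5,\qquad L=\sigma\sqrt{5\Lambda}.
\end{equation}
The constant $C_0\geqslant1$ is chosen so that $2^{-M}$, $(\frac{1+\vartheta}2)^M$ and $e^{-\kappa M/8}$ are all at most $e^{-\Lambda}=\epsilon^4$.

\subsection{The Drift}

We measure how far a nearly constant profile is from being matched by running a truncated density evolution for $M$ steps. Let $\cP$ be the space of pairs $g=(g_1,g_2)$ of locally Lipschitz functions on $(0,M]$ for which
\[
\|g\|=\max_i\big(\sup|g_i(s)|+\operatorname{ess\,sup}|sg_i'(s)|\big)<\infty .
\]
Given a real $g\in\cP$, let $A=1+g_1$ and $B=\kappa(1+g_2)$ on $(0,M]$, and $A=B=0$ beyond $M$. Define
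\[
\yy_0=\Delta_{\tanh\Lambda}\boxast\kappa\int_0^M\cexp(t\xx_\star)\dd t,\qquad\xx_j=\VV_A(\yy_j),\qquad\yy_{j+1}=\Delta_{\tanh\Lambda}\boxast\CC_B(\xx_j).
\]
These are finite measures, and they depend analytically on $g$ in total variation. The \emph{drift} of $g$ is
\[
v(g)=\ell(\yy_{M+1}-\yy_M).
\]

The next two lemmas are proved in Appendix~\ref{app:match}. The first says that this single number controls the whole fixed point equation.

\begin{lemma}\label{lem:drift}
If $\|g\|\leqslant M^{-2}$, then $|\yy_M-\yy_\star|=O(1/M)$ and $|\TT_{A,B}(\yy_M)-\yy_M|=O(|v(g)|+\epsilon^2)$. For the constant pair $g=(r,0)$ with $0\leqslant r\leqslant\epsilon$, we have $v(g)=-r+O(M\epsilon^2)$.
\end{lemma}

The second says that the derivatives of $v$ behave as if $v$ had a radius of convergence polynomial in $1/M$. A direct estimate in total variation would give a radius exponentially small in $M$, which is not enough.

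\begin{lemma}\label{lem:deriv}
If $\|g\|\leqslant1/M$, $\|f\|\leqslant1$ and $1\leqslant m\leqslant M+1$, then the coefficient of $r^m$ in $v(g+rf)$ has absolute value at most $K^m$.
\end{lemma}

\subsection{Correcting the Profile}\label{subsec:correct}

For a real function $\zeta$ to be chosen, define the profiles
\begin{equation}\label{eq:ab}
\begin{aligned}
a(e^u)&=e^{-u^2/\sigma^2}(1+\zeta(u))&&\text{for }|u|\leqslant L+2\Lambda,\\
b(e^u)&=\kappa\,e^{-u^2/\sigma^2}&&\text{for }-L+4\Lambda\leqslant u\leqslant L+6\Lambda,
\end{aligned}
\end{equation}
and set them to zero elsewhere. We view them from a \emph{position} $p\in[-L,L]$ by setting
\[
\varrho(p)=-p+p^2/\sigma^2,\qquad A_p(s)=e^{p^2/\sigma^2}a(e^ps),\qquad B_p(t)=e^{p^2/\sigma^2}b(e^{\varrho(p)}t),\qquad\TT_p=\TT_{A_p,B_p}.
\]
A change of variables gives
\begin{equation}\label{eq:frame}
\VV_a(e^{-p}\yy)=e^{-\varrho(p)}\VV_{A_p}(\yy),\qquad\CC_b(e^{-\varrho(p)}\xx)=e^{-p}\CC_{B_p}(\xx),\qquad\TT_{a,b}(e^{-p}\yy)=e^{-p}\TT_p(\yy).
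\end{equation}

\begin{theorem}\label{thm:match}
There is a continuous $\zeta$ with $|\zeta|\leqslant K^{-3}$ such that the following holds for all $|p|\leqslant L-1$. The pair $(A_p,B_p)$ is within $o(1)$ of $(1,\kappa)$, and there is a finite measure $\yy(p)\in\cY$ with
\[
\ell(\yy(p))=1,\qquad N(\yy(p))=o(1),\qquad|\TT_p(\yy(p))-\yy(p)|=O(\epsilon^2).
\]
All bounds are uniform in $p$.
\end{theorem}

\begin{proof}
Let $P$ be the Taylor polynomial of $v$ at $0$ of degree $M$. By Lemma~\ref{lem:deriv},
\begin{equation}\label{eq:taylor}
|v(g)-P(g)|\leqslant2^{-M}\quad\text{for real $g$ with }\|g\|\leqslant K^{-3}.
\end{equation}
By polarization, the $m$-linear form in $P$ extends to complex arguments with norm at most $(2eK)^m$. On the complex ball $\|g\|\leqslant K^{-3}$ we therefore have $\|P'(g)\|=O(K)$ and $\|P'(g)-P'(0)\|=O(1/K)$. Lemma~\ref{lem:drift} with $r=0$ and $r=\epsilon$, together with Lemma~\ref{lem:deriv} for $m=2$, gives $P(0)=O(M\epsilon^2)$ and $P'(0)(1,0)=-1+O(K^2\epsilon)$. Thus on this ball
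\begin{equation}\label{eq:Pprime}
P'(g)(1,0)=-1+o(1).
\end{equation}

For complex $p$ and holomorphic $\zeta$, define $g_p[\zeta]=(g_1,g_2)$ by
\[
1+g_1(s)=e^{(p^2-(p+u)^2)/\sigma^2}(1+\zeta(p+u)),\qquad1+g_2(s)=e^{(p^2-(\varrho(p)+u)^2)/\sigma^2},
\]
where $u=\max(\ln s,-\Lambda)\in[-\Lambda,\Lambda]$. This element of $\cP$ depends holomorphically on $p$. For $|p|\leqslant3L$ we have $\|g_p[0]\|=O(L\Lambda/\sigma^2)=O(\Lambda^{3/2}K^{-5})$.

Let $D_i$ be the disc $|p|<3L-iK^2$. Starting from $\zeta_0=0$, define on $D_i$
\[
\theta_i(p)=P(g_p[\zeta_i]),\qquad\zeta_{i+1}=\zeta_i+\theta_i .
\]
We claim that $\sup_{D_i}|\theta_i|\leqslant2^{-i}K^{-7/2}$ for $i\leqslant M$. This holds for $i=0$. Suppose it holds up to $i$, and let $p\in D_{i+1}$. The points $p+u$ are at distance at least $K^2/2$ from the boundary of $D_i$. Cauchy's estimate then shows that $g_p[\zeta_i]$ and $g_p[\zeta_{i+1}]$ have norm $O(K^{-7/2})\leqslant K^{-3}$, and that
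\[
\big\|g_p[\zeta_{i+1}]-g_p[\zeta_i]-\theta_i(p)(1,0)\big\|=O(\Lambda K^{-2})\sup_{D_i}|\theta_i| .
\]
Integrating $P'$ between these two points and using~\eqref{eq:Pprime}, we get $|\theta_{i+1}(p)|\leqslant\frac12\sup_{D_i}|\theta_i|$. This proves the claim.

Take $\zeta=\zeta_M$. It is real on the real axis, and $D_M$ contains $[-2L,2L]$. By~\eqref{eq:taylor}, $v(g_p[\zeta])=O(\epsilon^2)$ for all real $|p|\leqslant L$.

For such $p$, the profiles associated with $g_p[\zeta]$ agree with $(A_p,B_p)$ on $[e^{-\Lambda},M]$. Since the logarithmic slope of the Gaussian factor in~\eqref{eq:ab} is $o(1)$, we also have
\begin{equation}\label{eq:tails}
A_p(s),\,B_p(s)\leqslant2\max(s^{1/2},s^{-1/2})\quad\text{for all }s>0.
\end{equation}
The two pairs of profiles therefore differ by $O(e^{-\Lambda/2})=O(\epsilon^2)$ in $\|\cdot\|_*$. In particular $(A_p,B_p)$ is within $o(1)$ of $(1,\kappa)$. Let $\bar\yy_p$ be the measure $\yy_M$ obtained from $g_p[\zeta]$. Lemmas~\ref{lem:drift} and~\ref{lem:lin} give
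\[
|\bar\yy_p-\yy_\star|=O(1/M),\qquad|\TT_p(\bar\yy_p)-\bar\yy_p|=O(\epsilon^2).
\]
The function $p\mapsto p-\ln\ell(\bar\yy_p)$ is continuous and equals $p+o(1)$, so it takes every value $p'\in[-L+1,L-1]$. For such a $p$ we set $\yy(p')=e^{p'-p}\bar\yy_p$. By~\eqref{eq:frame}, this measure has the stated properties.
\end{proof}

Nearby members of this family are close to each other. Let $|p|,|p'|\leqslant L-1$, $|p-p'|\leqslant2\epsilon$ and $\hh=e^{p-p'}\yy(p')-\yy(p)$. By~\eqref{eq:frame}, both terms of $\hh$ are fixed by $\TT_p$ up to $O(\epsilon^2)$. So~\eqref{eq:lin} gives $|\hh-\cL\hh|\leqslant\delta|\hh|+O(\epsilon^2)$, and hence
\begin{equation}\label{eq:near}
\ell(\hh)=e^{p-p'}-1,\qquad N(\hh)\leqslant\frac{\delta\,|\ell(\hh)|}{1-\vartheta-\delta}+O(\epsilon^2).
\end{equation}

\section{Rate and Decoding}\label{sec:proof}

\subsection{The Ensemble}

We repeatedly use that $u^2/\sigma^2=5\Lambda+o(1)$ when $|u|=L+O(\Lambda)$. Set
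\[
S_1=e^{L+3\Lambda},\qquad S_2=\int a(s)\dd s=\Theta(e^{L-3\Lambda}),\qquad q_1=e^{\Lambda-L}/S_1,\qquad d=\lfloor S_2e^{L+4\Lambda}\rfloor,
\]
and define
\begin{align*}
\lambda^\circ(x)&=\frac1{S_2}\int a(s)\,e^{S_1s(x-1)}\dd s,\\
\rho^\circ(x)&=\frac{1+\epsilon}{S_1}\int b(t)\,e^{S_2t(x-1)}\dd t+q_1x+q_2x^{d-1},
\end{align*}
where $q_2$ makes $\rho^\circ(1)=1$. Since $\int b=\Theta(e^{L+\Lambda})$, we have $q_2=1-o(1)$. The checks of degree two start the wave, and the checks of degree $d$ complete the decoding. Discarding their messages shows that density evolution for $(\lambda^\circ,\rho^\circ)$ satisfies, for $j\geqslant1$,
\begin{equation}\label{eq:de}
S_2X_j=\VV_a(S_1Y_j)\ \text{ in }\cX,\qquad S_1Y_{j+1}\succeq(1+\epsilon)\,\CC_b(S_2X_j)\ \text{ in }\cY .
\end{equation}

All Poisson means $S_1s$ and $S_2t$ lie between $\Omega(e^\Lambda)$ and $O(e^{2L+5\Lambda})$, and $d=\Theta(e^{2L+\Lambda})$. Let $D=\lceil e^{3L}\rceil$. We obtain $(\lambda,\rho)$ from $(\lambda^\circ,\rho^\circ)$ by raising the Poisson degrees below $3$ to $3$ and lowering those above $D$ to $D$. By the Poisson tail bounds, this changes each distribution by at most
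\begin{equation}\label{eq:clip}
\eta_0=\exp(-\Omega(e^\Lambda))
\end{equation}
in total variation.

\subsection{The Rate}

\begin{lemma}\label{lem:rate}
The design rate of $(\lambda,\rho)$ is at least $1-\kappa-O(\epsilon)$.
\end{lemma}

\begin{proof}
Let $n_a=\int a(s)\dd s/s$ and $n_b=\int b(t)\dd t/t$. Both are $\Theta(\sigma)$. For finite measures $\xx$ and $\yy$, define the potential
\[
U(\xx,\yy)=\int a(s)\,\HH(\cc\varoast\vexp(s\yy))\frac{\mathrm ds}s+\int b(t)\big(1-\HH(\cexp(t\xx))\big)\frac{\mathrm dt}t-\langle[\xx],[\yy]\rangle .
\]
By~\eqref{eq:inner}, its differential is
\[
\mathrm dU=\big\langle[\VV_a(\yy)]-[\xx],\,\mathrm d[\yy]\big\rangle+\big\langle[\CC_b(\xx)]-[\yy],\,\mathrm d[\xx]\big\rangle .
\]
Let $U(p)$ be its value at $\yy=e^{-p}\yy(p)$ and $\xx=\VV_a(\yy)$. Let $|p-p'|\leqslant\epsilon$, and join the two corresponding pairs by a segment. Multiply $\yy$ by $e^p$ and $\xx$ by $e^{\varrho(p)}$ as in~\eqref{eq:frame}. In these units, Theorem~\ref{thm:match}, \eqref{eq:near} and Lemma~\ref{lem:lin} show that the segment has length $O(\epsilon)$ and that both differences in $\mathrm dU$ are $O(\epsilon)$ along it. Since $p+\varrho(p)=p^2/\sigma^2$, we get $|U(p)-U(p')|=O(\epsilon^2e^{-p^2/\sigma^2})$. Summing over a grid gives
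\begin{equation}\label{eq:Uconst}
|U(L-1)-U(-L+1)|=O(\epsilon\sigma).
\end{equation}

We evaluate $U$ at both ends, using $1-\HH(\cexp(t\xx))=\sum_k\gamma_ke^{-t\psi_\xx(k)}$. At either end, the term $-\langle[\xx],[\yy]\rangle$ is $O(e^{-5\Lambda})$, and the first integral lies in $[0,\kappa n_a]$.

At $p=L-1$ we have $\psi_\xx(k)\geqslant e^{-\varrho(p)}\kappa/4$. So $1-\HH(\cexp(t\xx))\leqslant\epsilon^4$ for $\ln t\geqslant\varrho(p)+\ln M$. The remaining values of $t$ contribute $O(\Lambda e^{-5\Lambda})$ to $n_b$. Hence $U(L-1)\leqslant\kappa n_a+O(\epsilon\sigma)$.

At $p=-L+1$ we have $\HH(\cexp(t\xx))\leqslant t\|\xx\|=O(te^{-\varrho(p)})$. This is $O(\epsilon^4)$ for $\ln t\leqslant\varrho(p)-\Lambda$, and the remaining values of $t$ again contribute $O(\Lambda e^{-5\Lambda})$. Hence $U(-L+1)\geqslant n_b-O(\epsilon\sigma)$.

With~\eqref{eq:Uconst} we conclude that $n_b/n_a\leqslant\kappa+O(\epsilon)$. Finally,
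\[
S_1S_2\int_0^1\lambda^\circ\geqslant(1-\epsilon)n_a,\qquad S_1S_2\int_0^1\rho^\circ\leqslant(1+\epsilon)n_b+S_1S_2(q_1+1/d)=(1+\epsilon)n_b+O(e^{-\Lambda}).
\]
Passing to $(\lambda,\rho)$ changes these quantities by $O(S_1S_2\eta_0)=o(\epsilon)$.
\end{proof}

\subsection{Following the Wave}

We say that a finite measure $\yy\in\cY$ is \emph{tracked at $p$} if $|p|\leqslant L-1$, $\ell(e^p\yy)=1$ and $N(e^p\yy-\yy(p))\leqslant\epsilon$.

\begin{lemma}\label{lem:track}
If $\yy$ is tracked at $p\geqslant-L+2$, then $(1+\epsilon)\TT_{a,b}(\yy)$ is tracked at some $p'\in[p-2\epsilon,\,p-\epsilon/2]$.
\end{lemma}

\begin{proof}
Write $e^p\yy=\yy(p)+\hh$, so that $\ell(\hh)=0$ and $|\hh|\leqslant\epsilon$. By~\eqref{eq:frame}, \eqref{eq:lin} and Theorem~\ref{thm:match},
\[
\yy^+:=e^p(1+\epsilon)\TT_{a,b}(\yy)=(1+\epsilon)\yy(p)+\cL\hh+\hh',\qquad|\hh'|\leqslant\delta\epsilon+O(\epsilon^2)\leqslant2\delta\epsilon .
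\]
Thus $|\ell(\yy^+)-1-\epsilon|\leqslant2\delta\epsilon$, and $p'=p-\ln\ell(\yy^+)$ lies in the stated interval. By~\eqref{eq:near} and the choice of $\delta$,
\[
N\big(\yy^+-e^{p-p'}\yy(p')\big)\leqslant\epsilon N(\yy(p))+\vartheta\epsilon+2\delta\epsilon+\frac{2\delta\epsilon}{1-\vartheta-\delta}+O(\epsilon^2)\leqslant\epsilon .
\]
Multiplying by $e^{p'-p}<1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first analyze density evolution for $(\lambda^\circ,\rho^\circ)$.

\emph{Starting the wave.} Let $p_0=L-2$. The checks of degree two give $1-\BB(Y_1)\geqslant q_1(1-\BB(\cc))$. Hence the measure $e^{p_0}S_1Y_1$ has $\omega(0)=\Omega(e^\Lambda)$. By~\eqref{eq:coord}, \eqref{eq:frame} and~\eqref{eq:tails}, the measure $\xx'=e^{\varrho(p_0)}S_2X_1$ satisfies
\[
\|\xx'\|\leqslant\BB(\xx')=O(e^{-\Lambda/2})=O(\epsilon^2).
\]
Define
\[
\yy^{(0)}=e^{-p_0}\,\CC_{B_{p_0}}\big(\xx'+\VV_{A_{p_0}}(\yy(p_0))\big),\qquad\yy^{(j+1)}=(1+\epsilon)\TT_{a,b}(\yy^{(j)}).
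\]
Adding a positive measure to an element of $\cX$ lowers it in the order $\succeq$. So $S_1Y_2\succeq\yy^{(0)}$, and~\eqref{eq:de} gives $S_1Y_{j+2}\succeq\yy^{(j)}$ for all $j$. By Lemma~\ref{lem:lin}, $|e^{p_0}\yy^{(0)}-\yy(p_0)|=O(\epsilon^2)$. By~\eqref{eq:near}, $\yy^{(0)}$ is therefore tracked at a position $p_0+O(\epsilon^2)$.

\emph{Reaching the end.} By Lemma~\ref{lem:track}, there is a $j\leqslant4L/\epsilon$ such that $\yy^{(j)}$ is tracked at some $p<-L+2$. Then
\[
\BB(X_{j+2})\leqslant S_2^{-1}e^{-\varrho(p)}\hat A_p(1/4)=O(S_2^{-1}e^{-L-5\Lambda})=o(1/d).
\]
Put $J=j+3$. By~\eqref{eq:bhat}, the checks of degree $d$ give $\BB(Y_J)\leqslant1-q_2(1-o(1))\leqslant1/2$. Every variable node has Poisson mean at least $e^\Lambda$, so $\BB(X_J)\leqslant\exp(-e^\Lambda/2)$.

\emph{Bounded degrees.} Now pass to $(\lambda,\rho)$. In each half-iteration, the total variation distance between the two evolutions is multiplied by at most $D$ and increased by at most $\eta_0$. Since $J\ln D=O(L^2/\epsilon)=o(e^\Lambda)$, equation~\eqref{eq:clip} shows that the evolution for $(\lambda,\rho)$ satisfies
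\[
\BB(X_J)\leqslant\exp(-\Omega(e^\Lambda))\leqslant1/(2D^2).
\]
All variable degrees are at least three, so~\eqref{eq:bhat} gives $\BB(X_{i+1})\leqslant(D\,\BB(X_i))^2$ for all $i$. Hence $D^2\BB(X_{J+i})\leqslant2^{-2^i}$.

By~\eqref{eq:param}, $L=O(\ln^{126}(1/\epsilon))$. Dividing $\epsilon$ by the constant in Lemma~\ref{lem:rate} gives all three claims.
\end{proof}

\section{Conclusion}

Standard irregular LDPC ensembles approach the capacity of every BMS channel under BP decoding with quasi-polynomial degrees. The ensembles constructed here have no variable nodes of degree two, so the stability obstruction of~\cite{LU21} does not arise. The matching is instead obtained from an approximate scaling symmetry.

Our bounds are asymptotic. The spectral gap in Lemma~\ref{lem:gap} comes from compactness, so we have no explicit value for how small $\epsilon$ must be. We have also not determined whether polynomial degrees suffice. In our argument, the main loss is that $K$ in Lemma~\ref{lem:deriv} grows with $M$.

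\appendix

\section{Appendix to Section~\ref{sec:wave}}\label{app:wave}

\begin{proof}[Proof of Lemma~\ref{lem:wave}]
Let $\mathcal K$ be the closure in $\cH$ of $\{[\yy]:\yy\in\cY,\ m_1(\yy)=1\}$. It is convex. It is compact because all moments lie in $[0,1]$. For $\hh\in\mathcal K$ we have $-\tilde\hh\geqslant1/2$ almost everywhere, so $\tilde\cc/(-\tilde\hh)$ is the Fourier coordinate of a nonzero vector $F(\hh)$, and $F$ is $4$-Lipschitz.

If $\hh=[\yy]$, then $F(\hh)=[\xx]$ for $\xx=\VV_1(\yy)$, and $\BB(\xx)\leqslant2$. For a general $\hh\in\mathcal K$, approximate it by such vectors and take a weak limit of the measures $\sqrt{1-\tau^2}\,\xx$. The function $(1-\tau^{2k})/\sqrt{1-\tau^2}$ is continuous on $[0,1]$ and vanishes at $1$. Hence $F(\hh)=[\xx]$ for some nonzero $\xx\in\cX$ in this case too.

The measure $\psi_\xx(1)\CC_1(\xx)$ has moments $\psi_\xx(1)/\psi_\xx(k)$. It defines a point of $\mathcal K$ that depends continuously on $\hh$. By Schauder's theorem, there is a pair with $m_1(\yy_\star)=1$, $\xx_\star=\VV_1(\yy_\star)$ and $\yy_\star=\CC_{\kappa'}(\xx_\star)$ for some $\kappa'>0$. Evaluating $-\langle[\xx_\star],[\yy_\star]\rangle$ in both representations gives
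\[
\kappa'=\sum_k\gamma_k\psi_\star(k)m_k(\yy_\star)=\int w\,\tilde\xx_\star\,\omega_\star\dd\xi=\int w\,\tilde\cc\dd\xi=\kappa .
\]

Suppose that $\xx_\star$ has finite mass $x$. Then $\yy_\star(\{1\})=\lim_km_k(\yy_\star)=\kappa/x$. The channel $\vexp(s\yy_\star)$ gives mass $e^{-s\kappa/x}$ to $[0,1)$. Integrating over $s$ gives $x=\cc([0,1))\,x/\kappa$, that is, $\HH(\cc)=\cc([0,1))$. This is impossible because $\cc((0,1))>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
The operator $\cL$ is compact. Its nonzero eigenvalues are those of the self-adjoint operator $\sC^{1/2}\sV\sC^{1/2}$, so they are real. We show that every real eigenvector $g$ of $\cL^*=\sV\sC$ whose eigenvalue $\alpha$ satisfies $|\alpha|\geqslant1$ has $\langle[\yy_\star],g\rangle\neq0$. Since $\cL\yy_\star=\yy_\star$, this forces $\alpha=1$ and a one-dimensional eigenspace. The eigenvalue $1$ is then algebraically simple because $\ell(\yy_\star)=1$, and the lemma follows.

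For $g\in\cH$ let
\[
\phi_g(\tau)=\langle g,\Delta_\tau-\Delta_0\rangle=\sum_k\gamma_km_k(g)\tau^{2k}.
\]
The operators $\sV$ and $\sC$ are the convolutions with the positive measures
\[
\int s\,\cc\varoast\vexp(s\yy_\star)\dd s\qquad\text{and}\qquad\mu=\kappa\int t\cexp(t\xx_\star)\dd t .
\]
By~\eqref{eq:persp}, there are positive integral operators $\sV^\sharp$ and $\sC^\sharp$ on functions on $[0,1)$ such that $\phi''_{\sV g}=\sV^\sharp\phi_g''$ and $\phi''_{\sC g}=\sC^\sharp\phi_g''$ almost everywhere. Explicitly,
\[
\sC^\sharp F(\tau)=\int u^2F(u\tau)\,\mu(\mathrm du).
\]
Here Fubini's theorem applies because $|\phi_g''|\leqslant\phi''_{\bar g}$, where $\bar g\in\cH$ has moments $|m_k(g)|$.

Taylor's formula gives $\langle[\yy_\star],g\rangle=\int_0^1\phi_g''W_y\dd\tau$ and $-\langle[\xx_\star],g\rangle=\int_0^1\phi_g''W_x\dd\tau$, where
\[
W_y(\tau)=\int(u-\tau)^+\,\yy_\star(\mathrm du),\qquad W_x(\tau)=\int(1-\max(u,\tau))\,\xx_\star(\mathrm du)>0 .
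\]
By~\eqref{eq:eigen}, the identities
\[
\int(\sV^\sharp F)W_y=\int FW_x,\qquad\int(\sC^\sharp F)W_x=\int FW_y
\]
hold for even polynomials $F$. A finite measure on $[0,1]$ is determined by its even moments, so they hold for all Borel $F\geqslant0$.

Now let $g$ be an eigenvector as above, and put $F=\phi_g''$. This is a nonzero analytic function on $(-1,1)$, so $0<\int|F|W_y<\infty$. We have
\[
|\alpha|\int|F|W_y\leqslant\int(\sV^\sharp|\sC^\sharp F|)W_y=\int|\sC^\sharp F|W_x\leqslant\int(\sC^\sharp|F|)W_x=\int|F|W_y .
\]
Equality must hold throughout. So for almost every $\tau$, the function $u\mapsto F(u\tau)$ does not change sign on the positive part of the support of $\mu$. This support contains $1$, as one sees by letting $t\to0$. It also contains arbitrarily small positive numbers, because $\xx_\star$ has infinite mass and so charges $(0,1)$. By analyticity, $F$ has a strict sign just to the right of $0$. Hence $F$ never takes the opposite sign, and $\langle[\yy_\star],g\rangle=\int FW_y\neq0$.
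\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Near $\yy_\star$ we have $\omega_\yy\geqslant1/4$, and near $\xx_\star$ we have $\psi_\xx\geqslant\kappa/4$. On $[\kappa/4,\infty)$, a Laplace transform $\hat A$ and its derivative are bounded by $\|A\|_*$. The Lipschitz claims follow from~\eqref{eq:coord} and Lemma~\ref{lem:hilbert}.

Let $\xx=\VV_A(\yy)$ and $\xx'=\VV_A(\yy')$. Taking difference quotients in~\eqref{eq:coord} gives $\TT_{A,B}(\yy)-\TT_{A,B}(\yy')=\sC'\sV'(\yy-\yy')$. Here $\sV'$ and $\sC'$ are the self-adjoint operators with multipliers
\[
\frac{\tilde\cc(\xi)}{\omega_\yy(\xi)\omega_{\yy'}(\xi)}+O(\|A-1\|_*)\qquad\text{and}\qquad\frac{\kappa}{\psi_\xx(k)\psi_{\xx'}(k)}+O(\|B-\kappa\|_*).
\]
Let $(A,B)\to(1,\kappa)$ and $\yy,\yy'\to\yy_\star$ along any sequence. The first multiplier is bounded and converges in $w$-measure, so $\sV'\to\sV$ strongly. The second converges for each $k$. This convergence is uniform in $k$, since $\psi_\xx$ and $\psi_{\xx'}$ are nondecreasing and $\psi_\star(k)\to\infty$. So $\sC'\to\sC$ in norm. Because $\sC$ is compact, $\|\sC(\sV'-\sV)\|=\|(\sV'-\sV)\sC\|\to0$. Hence $\sC'\sV'\to\cL$ in norm, which gives~\eqref{eq:lin}.
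\end{proof}

\section{Appendix to Section~\ref{sec:match}}\label{app:match}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Check convolution with $\Delta_{\tanh\Lambda}$ moves a measure $\yy$ by at most $m_1(\yy)\sech\Lambda$ in $\cH$. Therefore $|\yy_0-\yy_\star|=O(\epsilon^2)$, and as long as $\yy_j$ is near $\yy_\star$,
\begin{equation}\label{eq:pseudo}
|\yy_{j+1}-\TT_{A,B}(\yy_j)|=O(\epsilon^2).
\end{equation}
For general $g$, put $r=0$ and $\beta=M^{-2}$. For $g=(r,0)$, put $\beta=\epsilon^2$. In both cases $(A,B)$ is within $O(\beta)$ of $(1+r,\kappa)$. Let $q_j=\ell(\yy_j)$. Comparing $\yy_j$ with $q_j\yy_\star$ by means of~\eqref{eq:homog} and Lemma~\ref{lem:lin} gives
\[
N(\yy_{j+1})\leqslant(\vartheta+\delta)N(\yy_j)+O(\beta),\qquad\Big|q_{j+1}-\frac{q_j}{1+r}\Big|\leqslant\delta N(\yy_j)+O(\beta).
\]
By induction, $N(\yy_j)=O(\beta)$ and $q_j=1+O(M(r+\beta))$ for $j\leqslant M+1$. So the iterates do stay near $\yy_\star$. This proves the bound on $|\yy_M-\yy_\star|$ and the formula for $v((r,0))=q_{M+1}-q_M$.

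Now let $\hh_j=\yy_{j+1}-\yy_j$. By~\eqref{eq:pseudo} and~\eqref{eq:lin}, $|\hh_{j+1}-\cL\hh_j|\leqslant\delta|\hh_j|+O(\epsilon^2)$. Hence $Z_j=N(\hh_j)-|\ell(\hh_j)|$ satisfies
\[
Z_{j+1}\leqslant(\vartheta+\delta)N(\hh_j)-(1-\delta)|\ell(\hh_j)|+O(\epsilon^2)\leqslant\tfrac{1+\vartheta}2Z_j+O(\epsilon^2).
\]
By the choice of $M$ we get $Z_M\leqslant O(\epsilon^2)$. Thus $|\hh_M|=Z_M+2|v(g)|\leqslant2|v(g)|+O(\epsilon^2)$, and~\eqref{eq:pseudo} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deriv}]
We introduce a scale of norms in which both convolutions are bounded. We then show that long products of linearized steps cost only a power of $M$ in these norms. A majorant series completes the argument.

\emph{Step 1: Norms.} For $0\leqslant\beta\leqslant\pi/8$, let $E_\beta$ be the closure of $\{\tanh z:|\operatorname{Im}z|\leqslant\beta\}$. It lies in the closed unit disc. For a finite signed measure $\hh$, let $\|\hh\|_\beta$ be the supremum of $|\int\phi\dd\hh|$ over even complex functions $\phi$ that are continuous on $E_\beta$, holomorphic in its interior, and bounded by $1$. This norm is nonincreasing in $\beta$, and $\|\cdot\|_0$ is the total variation norm. For either convolution $*$,
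\begin{equation}\label{eq:prod}
\|\hh*\hh'\|_{\beta+\beta'}\leqslant2\|\hh\|_\beta\|\hh'\|_{\beta'} .
\end{equation}
To see this, it suffices to check that $\int\phi\dd(\Delta_\tau*\Delta_{\tau'})$ extends holomorphically to $E_\beta\times E_{\beta'}$ with absolute value at most $2$. For $\varoast$, it equals $\sum_\pm\frac{1\pm\tau\tau'}2\phi(\tanh(z\pm z'))$. For $\boxast$, it equals $\phi(\tanh z'')$, where
\[
e^{-2z''}=\frac1{e^{2z}+e^{-2z'}}+\frac1{e^{-2z}+e^{2z'}} .
\]
The sector $|\arg|\leqslant2\max(\beta,\beta')$ is closed under sums and inverses, so $|\operatorname{Im}z''|\leqslant\max(\beta,\beta')$.

\emph{Step 2: Linearized steps.} Along the iteration for $g$, define
\[
\sV_j\hh=\int_0^MsA(s)\,\cc\varoast\vexp(s\yy_j)\varoast\hh\dd s,\qquad\sC_j\hh=\Delta_{\tanh\Lambda}\boxast\int_0^MtB(t)\cexp(t\xx_j)\boxast\hh\dd t .
\]
By~\eqref{eq:prod}, $\sV_j$ has norm $O(M^2)$ for each $\|\cdot\|_\beta$. Let $\sR=\sC_j\sV_j\sC_{j-1}\cdots\sV_{i+1}\sC_i$ with $i\leqslant j\leqslant M$, and let $\eta=\pi/(16(M+1))$. We claim that for $\hh$ of total mass zero and $\beta+\eta\leqslant\pi/8$,
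\begin{equation}\label{eq:chain}
\|\sR\hh\|_{\beta+\eta}=O(M^5)\,\|\hh\|_\beta .
\end{equation}

We first apply $\sR$ to the direction of scaling. Since $[\xx_j]\boxast\cexp(t\xx_j)$ is the $t$-derivative of $\cexp(t\xx_j)$, integration by parts gives
\[
\sC_j(-[\xx_j])=\Delta_{\tanh\Lambda}\boxast\Big(\int_0^M(tB)'\big(\cexp(t\xx_j)-\Delta_0\big)\dd t-MB(M)\big(\cexp(M\xx_j)-\Delta_0\big)\Big).
\]
Every channel is $\succeq\Delta_0$, and $(tB)'\leqslant(1+3/M)B$ because $\|g\|\leqslant1/M$. Therefore $\sC_j(-[\xx_j])\preceq(1+3/M)[\yy_{j+1}]$. The same computation with $\Delta_1-\cc\varoast\vexp(s\yy_j)\succeq0$ gives $\sV_j[\yy_j]\preceq(1+3/M)(-[\xx_j])$. These operators preserve the order, so
\begin{equation}\label{eq:perron}
\sR(-[\xx_i])\preceq O(1)\,[\yy_{j+1}].
\end{equation}

For a test function $\phi$, write $\sR^*\phi(\tau)=\int\phi\dd(\sR\Delta_\tau)$. Let $\phi_0=\frac12z\tanh z$ and $\Phi_0=\sR^*\phi_0$. Only the values of $\phi_0$ on $|z|\leqslant\Lambda$ enter, and $\Phi_0$ is even, continuous and convex in $\tau$. Each $\yy_i$ has mass at most $2M$. By convexity and~\eqref{eq:perron},
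\[
(\Phi_0(1)-\Phi_0(0))\int(1-\tau)\dd\xx_i\leqslant\int(\Phi_0(1)-\Phi_0(\tau))\dd\xx_i\leqslant O(1)\int\phi_0\dd\yy_{j+1}=O(M\Lambda).
\]
Keeping only the event that the Poisson process is empty gives $\xx_i\geqslant\frac12\int_0^Me^{-2Ms}\dd s\;\cc$ as measures. Hence $\int(1-\tau)\dd\xx_i=\Omega(1/M)$, and
\begin{equation}\label{eq:Phi0}
\Phi_0(1)-\Phi_0(0)=O(M^3).
\end{equation}

Next we compare a general $\phi$ with $\phi_0$. Let
\[
\cD=(1-\tau^2)^2\partial_\tau^2=\partial_z^2+2\tanh(z)\,\partial_z,
\]
so that $\cD\phi_0=1$. The function $\sR^*\phi$ is an integral of functions $\phi^G$ against a finite positive measure on nonnegative matrices $G$, and this measure does not depend on $\phi$. Writing $\tau'=\tanh z'$, we have
\[
e^{2z'}=\frac{G_{11}e^{2z}+G_{12}}{G_{21}e^{2z}+G_{22}},
\]
so $|\operatorname{Im}z'|\leqslant|\operatorname{Im}z|$. By~\eqref{eq:persp},
\[
\cD\phi^G(z)=Q_G(z)\,(\cD\phi)(z'),\qquad Q_G(z)=(e_1+e_2)(\mathrm dz'/\mathrm dz)^2 .
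\]
The function $Q_G$ is a product of a bounded number of factors $(\alpha_1e^{2z}+\alpha_2)^{\pm1}$ with $\alpha_1,\alpha_2\geqslant0$. Consequently $|Q_G(z+u)|=\Theta(Q_G(z))$ for real $z$, $|u|\leqslant1$ and $|\operatorname{Im}u|\leqslant\pi/8$, with absolute constants.

Let $Q=\cD\Phi_0$, which is the integral of $Q_G$. If $|\phi|\leqslant1$ on $E_{\beta+\eta}$, then Cauchy's estimate gives $|\cD\phi|=O(\eta^{-2})$ on $|\operatorname{Im}z|\leqslant\beta$. Hence on this strip
\[
|\cD\sR^*\phi(z)|=O(\eta^{-2})\,Q(\operatorname{Re}z),\qquad Q(\operatorname{Re}z)=O(1)\int_{\operatorname{Re}z}^{\operatorname{Re}z+1}Q .
\]
Every even function $\Phi$, viewed as a function of $z$, satisfies
\[
\Phi(z)-\Phi(0)=\int_0^z\cD\Phi(u)\,\frac{\cosh u\,\sinh(z-u)}{\cosh z}\dd u .
\]
For $\operatorname{Re}z\geqslant0$, integrate along the real axis to $\operatorname{Re}z$ and then vertically. The kernel is bounded on this path, so $|\sR^*\phi-\sR^*\phi(0)|=O(\eta^{-2})\int_0^\infty Q$ on $E_\beta$. For real $z\to\infty$ the kernel increases to $e^{-u}\cosh u\geqslant1/2$. Applying the formula to $\Phi_0$ and using~\eqref{eq:Phi0} gives $\int_0^\infty Q=O(M^3)$. Since $\hh$ annihilates constants, \eqref{eq:chain} follows.

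\emph{Step 3: Majorants.} Replace $g$ by $g+rf$. Let $\mathsf X_j(r)$ and $\mathsf Y_j(r)$ be the resulting changes in $[\xx_j]$ and $[\yy_j]$. They are power series in $r$ without constant term, their coefficients have total mass zero, and $\mathsf Y_0=0$. Expanding the exponential gives $\mathsf X_j=\sV_j\mathsf Y_j+\mathsf F_j$, where
\begin{align*}
\mathsf F_j={}&r\int_0^Mf_1(s)\big(\cc\varoast\vexp(s\yy_j)\varoast e^{s\mathsf Y_j}-\Delta_1\big)\dd s\\
&+\int_0^MA(s)\,\cc\varoast\vexp(s\yy_j)\varoast\big(e^{s\mathsf Y_j}-\Delta_0-s\mathsf Y_j\big)\dd s
\end{align*}
and $e^{s\mathsf Y_j}$ is the exponential series for $\varoast$. In the same way $\mathsf Y_{j+1}=\sC_j\mathsf X_j+\mathsf G_j$, where $\mathsf G_j$ is the analogous expression for $\boxast$ in $\mathsf X_j$.

For $1\leqslant m\leqslant M+1$, let $c_m$ be the largest $\|\cdot\|_{(2m-1)\eta}$-norm of the coefficients of $r^m$ in $\mathsf X_0,\dots,\mathsf X_M$ and $\mathsf Y_1,\dots,\mathsf Y_{M+1}$. Put $c(r)=\sum_mc_mr^m$. The coefficient of $r^m$ in $\mathsf F_j$ or $\mathsf G_j$ is built from products of two kinds: at least two coefficients whose orders sum to $m$, or coefficients whose orders sum to $m-1$. In both cases the widths add up to at most $(2m-2)\eta$. By~\eqref{eq:prod}, the $\|\cdot\|_{(2m-2)\eta}$-norm of this coefficient is at most $O(M)$ times the coefficient of $r^m$ in
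\[
\Psi(r,c(r)),\qquad\text{where }\Psi(r,c)=re^{2Mc}+e^{2Mc}-1-2Mc .
\]

Unrolling the recursions expresses $\mathsf X_j$ and $\mathsf Y_{j+1}$ as sums of $O(M)$ terms. Each term is some $\mathsf F_i$ or $\mathsf G_i$, acted on by at most one chain $\sR$ and at most two further operators of the form $\sV_{i'}$. By~\eqref{eq:chain}, $c_m$ is at most $K_0$ times the coefficient of $r^m$ in $\Psi(r,c(r))$, where $1\leqslant K_0=O(M^{11})$. That coefficient involves only $c_1,\dots,c_{m-1}$.

Set $c_*=1/(16K_0M^2)$ and $r_*=c_*/(4K_0)$. Then $K_0\Psi(r_*,c_*)\leqslant c_*$. By induction on $m$, the partial sums of $c(r_*)$ are therefore at most $c_*$. Hence $c_m\leqslant r_*^{-m}$, and $1/r_*=O(M^{24})$.

Finally, $\ell$ is integration against $\kappa^{-1}\sum_k\gamma_k\psi_\star(k)\tau^{2k}$, which converges absolutely on the closed unit disc. So the coefficient of $r^m$ in $v(g+rf)$ is $O(c_m)$. This is at most $K^m$ for small $\epsilon$.
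\end{proof}

\end{document}
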